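\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{On spread sets in independent noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be an $a$-spread random set with at most $r$ elements, and let $X_p$ be an independent Bernoulli-$p$ set.
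We prove that if $p\ge C_\eps a\log(2r/\delta)$, then $B\cup X_p$ can be coupled to lie inside a Bernoulli set of density $p+(1+\eps)a$ with probability at least $1-\delta$.
This proves a coupling conjecture of Tran, with the asymptotically optimal constant in the density increment.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Background and main results}
Spread measures obey the same upper bounds on inclusion probabilities as product measures.
Nevertheless, containing a spread set in a product random set can cost a logarithmic factor in the density.
Tran \cite{Tran} conjectured that this cost can be paid in advance: once a logarithmic reserve of independent noise is present, adding a spread set should be worth no more than a constant multiple of the spread parameter.
We prove the conjecture and show that any constant larger than $1$ works.

We begin with notation.
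All random sets are subsets of $[N]=\{1,\ldots,N\}$, and no constant depends on $N$.
Let $\mu_p$ be the product Bernoulli-$p$ measure on $2^{[N]}\cong\{0,1\}^N$, with the convention $\mu_p=\mu_1$ for $p>1$.
The symbol $X_p$ stands for a set of law $\mu_p$ that is independent of the other sets in the same expression.
For $p,q\in[0,1]$ we put
\[
    p\oplus q=p+q-pq,
\]
so that $X_p\cup X_q$ has law $\mu_{p\oplus q}$.

\begin{definition}
A random set $B$ is \emph{$a$-spread} if
\begin{equation}\label{eq:spread}
    \PP(I\subseteq B)\le a^{|I|}\qquad\text{for all }I\subseteq[N].
\end{equation}
\end{definition}

\begin{definition}
For random sets $Y$ and $Y'$, we write $Y\preceq_\delta Y'$ if their laws have a coupling in which $\PP(Y\subseteq Y')\ge1-\delta$.
\end{definition}

\begin{remark}\label{rem:order}
By Strassen's theorem \cite{Strassen}, $Y\preceq_\delta Y'$ holds if and only if $\PP(Y\in\cF)\le\PP(Y'\in\cF)+\delta$ for every increasing family $\cF$.
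Relations of this kind can be chained, with the errors adding.
They also survive taking the union of both sides with $X_p$.
\end{remark}

Frankston, Kahn, Narayanan, and Park \cite{FKNP}, building on work of Alweiss, Lovett, Wu, and Zhang \cite{ALWZ}, proved the fractional expectation threshold conjecture of Talagrand \cite{Talagrand}.
Combined with Remark~\ref{rem:order}, their theorem shows that an $a$-spread set $B$ with $|B|\le r$ satisfies
\begin{equation}\label{eq:FKNP}
    B\preceq_{1/4}X_{Ca\log(2r)}
\end{equation}
for an absolute constant $C$.
The logarithm cannot be removed from \eqref{eq:FKNP}, but two recent theorems avoid it by changing the conclusion.
Li \cite{Li} proved that $B$ is contained in the union of two suitably coupled sets of law $\mu_a$.
These two sets are dependent, so their union need not have a product law.
Fang and Wang \cite{FW} adapted Li's method to prove
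\begin{equation}\label{eq:FW}
    B\cap X_t\preceq_0X_{ta/(1-t+ta)}\qquad(0<t<1).
\end{equation}
Here the dominating set has a product law, but part of $B$ is discarded, and the bound degenerates as $t\to1$.

Tran's conjecture \cite[Conjecture~4.1]{Tran} asks for a single product measure and discards nothing.

\begin{conjecture}[Reserve coupling]\label{conj:tran}
There is an absolute constant $C$ such that, if $B$ is $a$-spread, $|B|\le r$ almost surely with $r\ge1$, and $p\ge Ca\log(2r)$, then
\[
    B\cup X_p\preceq_{1/4}X_{p+Ca}.
\]
\end{conjecture}

\begin{remark}
Conjecture~\ref{conj:tran} contains \eqref{eq:FKNP}.
In the other direction, \eqref{eq:FKNP} gives the conjecture with the increment $Ca\log(2r)$ in place of $Ca$, and we know of no better general bound.
Tran announces the conjecture, with proofs omitted, for several classes of laws, including strongly Rayleigh laws and laws with log-concave multiaffine generating polynomials \cite[Section~4]{Tran}.
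\end{remark}

Our main theorem says that, in the presence of the reserve, an arbitrary $a$-spread set is dominated by a Bernoulli set of almost the same density $a$.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there is $C_\eps\ge3$ with the following property.
Let $a>0$, $r\ge1$, and $\delta\in(0,1)$, and let $B$ be an $a$-spread random set with $|B|\le r$ almost surely.
If $C_\eps a\log(2r/\delta)\le p\le1$, then
\[
    B\cup X_p\preceq_\delta X_{p\oplus(1+\eps)a}.
\]
\end{theorem}

Take $\eps=1$ and $\delta=1/4$.
Since $p\oplus2a\le p+2a$ and $\log(8r)\le3\log(2r)$, we obtain:

\begin{corollary}[Reserve coupling conjecture]\label{cor:tran}
Conjecture~\ref{conj:tran} holds.
\end{corollary}

\begin{remark}
The factor $1+\eps$ cannot be replaced by $1-\eps$.
Fix $p\in(0,1)$, let $N=r\lceil\log^2r\rceil$, and let $B$ be a uniform $r$-subset of $[N]$.
Then $B$ is $a$-spread for $a=r/N$, and $a\log r\to0$ as $r\to\infty$.
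The size of $B\cup X_p$ is $pN+(1-p)r+o(r)$ with high probability, whereas that of $X_{p\oplus(1-\eps)a}$ is $pN+(1-\eps)(1-p)r+o(r)$.

The order of the reserve is also optimal, by the example in \cite[Section~4]{Tran}.
Let $B$ pick one uniform element, independently, from each of $r$ disjoint blocks of size $1/a$.
If $u\le\min\{1/2,(a\log r)/3\}$, then $X_u$ meets all the blocks with probability at most $(1-r^{-2/3})^r=o(1)$.
\end{remark}

By Remark~\ref{rem:order}, Theorem~\ref{thm:main} limits the sets whose presence can move the threshold of an increasing family.

\begin{corollary}
Let $\eps,a,r,\delta,p$ be as in Theorem~\ref{thm:main}, and let $\cF\subseteq2^{[N]}$ be increasing.
No $a$-spread random set takes all its values in
\[
    \bigl\{S:\ |S|\le r,\ \ \PP(S\cup X_p\in\cF)>\mu_{p+(1+\eps)a}(\cF)+\delta\bigr\}.
\]
\end{corollary}

The reserve is not used up, so the same noise serves for a whole sequence of adaptively chosen sets.

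\begin{corollary}\label{cor:adaptive}
Let $B_1,\ldots,B_k$ be random sets of size at most $r$.
Suppose that each $B_i$ is $a_i$-spread conditionally on $B_1,\ldots,B_{i-1}$, where $a_i\in(0,a]$ are constants.
If $C_\eps a\log(2kr/\delta)\le p\le1$, then
\[
    B_1\cup\cdots\cup B_k\cup X_p\preceq_\delta X_{p+(1+\eps)(a_1+\cdots+a_k)}.
\]
\end{corollary}

\begin{remark}
Tran introduced Conjecture~\ref{conj:tran} as a route to the ``second'' conjecture of Kahn and Kalai \cite{KK}.
That conjecture bounds the threshold for containing a graph $H$ in $G_{n,p}$ by $O(\log(2e(H)))$ times the least $p$ at which every subgraph of $H$ has at least $1/2$ expected copies.
It follows from Corollary~\ref{cor:tran} and \cite[Proposition~4.4]{Tran}.
We claim no priority for this consequence.
\end{remark}

\subsection{Proof strategy}
We absorb $B$ in rounds.
One round adds a Bernoulli set $W$ of density about $ta$, where $t$ is a small constant, and covers about a $t$-fraction of $B$ with it.
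We would like the uncovered part $M$ to be $(1-t)a$-spread \emph{conditionally} on the Bernoulli set built so far.
The densities spent in successive rounds would then form a geometric series with sum about $a$.

The coupling in \eqref{eq:FW} makes $M$ a $(1-t)a$-spread set, but only unconditionally.
In the block example above, conditioning on $W$ reveals which blocks it misses, and on those blocks $M$ is no more spread than $B$ was.
This is where the reserve enters.
We mix $W$ with a much denser independent set $R$ and condition only on $U=W\cup R$.
Given $U$, the set $W$ is a sparse random sample of $U$, so most of the information in $W$ is lost.
Hypercontractivity turns this into a bound on a moment of $\PP(I\subseteq M\mid U)$ of order about $\log r$, which is enough for a union bound over all subsets $I$ of $M$.

For sparse product measures, hypercontractivity applies only to \emph{global} functions in the sense of Keevash, Lifshitz, Long, and Minzer \cite{KLLM}.
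We therefore need two facts about the function $\PP(I\subseteq M\mid W)$ that \eqref{eq:FW} does not supply.

The first is a bound on its maximum.
We give each element of $[N]$ a random arrival time and each element of $B$ a random deadline, and we couple them so that every deadline is met.
The set $W$ consists of the earliest arrivals.
An element of $M$ still has to arrive by its deadline, and this is usually unlikely whatever $W$ is.
The coupling comes from a multilevel version of the signed kernel argument of Li \cite{Li} and Fang and Wang \cite{FW}.

The second is that fixing a few points of $W$ does not increase the mean of the function by much.
We obtain this by choosing, among all couplings that meet the deadlines, the one closest to independence.

Section~\ref{sec:deadline} constructs the coupling, Section~\ref{sec:moment} proves the moment bound, and Section~\ref{sec:proof} combines them.

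\subsection*{Use of Artificial Intelligence}
The proofs and the text of this paper were produced by an AI model.

\section{Proof of deadline coupling theorem}\label{sec:deadline}
Fix $m\ge2$, numbers $0<p_1<\cdots<p_m=1$, and positive weights $w_1,\ldots,w_m$ with sum $1$.
Write $v_j=w_1+\cdots+w_j$.
The \emph{arrival times} $\xi=(\xi_i)_{i\in[N]}$ and the \emph{deadlines} $\tau=(\tau_i)_{i\in[N]}$ are random vectors in $[m]^N$, each with independent coordinates, such that
\[
    \PP(\xi_i\le j)=p_j\qquad\text{and}\qquad\PP(\tau_i=j)=w_j.
\]
The set $W=\{i:\xi_i=1\}$ has law $\mu_{p_1}$.
Put
\begin{equation}\label{eq:Lambda}
    \Lambda=\frac{w_1}{p_1}+\sum_{j=2}^m\frac2{w_j}\left(\frac{v_j^2}{p_j}+\frac{v_{j-1}^2}{p_{j-1}}\right).
\end{equation}

\begin{theorem}[Deadline coupling]\label{thm:deadline}
Let $B$ be $a$-spread and independent of $\tau$, and suppose that $a\Lambda\le1$.
Then the pair $(B,\tau)$ can be coupled with $\xi$ so that, almost surely,
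\begin{equation}\label{eq:met}
    \xi_i\le\tau_i\qquad\text{for all }i\in B,
\end{equation}
and
\begin{equation}\label{eq:no-leak}
    \PP(J\subseteq W\mid B,\tau)\le p_1^{|J\setminus B|}\qquad\text{for all }J\subseteq[N].
\end{equation}
\end{theorem}

We first define the kernel on one coordinate.
For $g\colon[m]\to\mathbb R$, let $A_jg=\EE[g(\xi_1)\mid\xi_1\le j]$, and set
\[
    (\mathsf Hg)(1)=A_1g,\qquad
    (\mathsf Hg)(j)=\frac{v_jA_jg-v_{j-1}A_{j-1}g}{w_j}\quad(2\le j\le m).
\]
The operator $\mathsf H$ need not preserve positivity.

\begin{lemma}\label{lem:kernel}
The value $(\mathsf Hg)(j)$ depends only on $g(1),\ldots,g(j)$.
Moreover,
\[
    \mathsf H1=1,\qquad
    \EE(\mathsf Hg)(\tau_1)=\EE g(\xi_1),\qquad
    \EE(\mathsf Hg)(\tau_1)^2\le\Lambda\,\EE g(\xi_1)^2.
\]
\end{lemma}
\begin{proof}
The first two assertions are immediate from the definition.
The sum $\sum_jw_j(\mathsf Hg)(j)$ telescopes to $A_mg=\EE g(\xi_1)$.
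By Cauchy--Schwarz, $(A_jg)^2\le\EE g(\xi_1)^2/p_j$.
Together with $(x-y)^2\le2x^2+2y^2$, this gives the last assertion.
\end{proof}

The next proof follows the argument given by Fang and Wang \cite{FW} for two levels.

\begin{lemma}\label{lem:exists}
Under the hypotheses of Theorem~\ref{thm:deadline}, some coupling of $(B,\tau)$ with $\xi$ satisfies \eqref{eq:met}.
\end{lemma}
\begin{proof}
Let $\tau^B\in[m]^N$ agree with $\tau$ on $B$ and equal $m$ elsewhere.
Condition \eqref{eq:met} says that $\xi\le\tau^B$ coordinatewise.
It is enough to couple $\xi$ and $\tau^B$ in this way, because $(B,\tau)$ can afterwards be sampled given $\tau^B$.
By Strassen's theorem \cite{Strassen}, this is possible provided that
\begin{equation}\label{eq:downset}
    \PP(\tau^B\in\cD)\le\PP(\xi\in\cD)
\end{equation}
for every decreasing set $\cD\subseteq[m]^N$.

Fix such a set and let $f=\one_\cD$.
For $S\subseteq[N]$, let $\mathsf K_S$ be the tensor product of $\mathsf H$ on the coordinates in $S$ and of the map $g\mapsto\EE g(\xi_1)$ on the other coordinates.
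By Lemma~\ref{lem:kernel}, $(\mathsf K_Sf)(\tau)$ depends only on the values of $f$ on $\{x:x\le\tau^S\}$.
If $\tau^S\in\cD$, all these values are $1$, and so $(\mathsf K_Sf)(\tau)=(\mathsf K_S1)(\tau)=1$.
Hence
\begin{equation}\label{eq:square}
    \one_\cD(\tau^S)\le(\mathsf K_Sf)(\tau)^2.
\end{equation}

Write $f=\sum_If_I$ for the orthogonal (Efron--Stein) decomposition under the law of $\xi$.
Thus $f_I$ depends only on the coordinates in $I$ and has mean zero in each of them.
We have $\mathsf K_Sf_I=\mathsf H^{\otimes I}f_I$ if $I\subseteq S$, and $\mathsf K_Sf_I=0$ otherwise.
Since $\mathsf H$ preserves means, the functions $\mathsf H^{\otimes I}f_I$ are orthogonal under the law of $\tau$.
The operator $\mathsf H^{\otimes I}$ has norm at most $\Lambda^{|I|/2}$, so
\[
    \EE(\mathsf K_Sf)(\tau)^2\le\sum_{I\subseteq S}\Lambda^{|I|}\,\EE f_I(\xi)^2.
\]
Now take $S=B$ and average.
By \eqref{eq:square} and \eqref{eq:spread},
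\[
    \PP(\tau^B\in\cD)\le\sum_I(a\Lambda)^{|I|}\,\EE f_I(\xi)^2\le\EE f(\xi)^2=\PP(\xi\in\cD).
\]
This is \eqref{eq:downset}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deadline}]
Let $P$ be the law of $(B,\tau)$, restricted to its support, and let $Q$ be the law of $\xi$.
Call a value $x$ of $\xi$ \emph{compatible} with a value $y$ of $(B,\tau)$ if they satisfy \eqref{eq:met}.
The couplings $\pi$ of $P$ and $Q$ supported on compatible pairs form a compact set, which is nonempty by Lemma~\ref{lem:exists}.
Choose one that minimizes
\begin{equation}\label{eq:chi}
    \sum_{y,x}\frac{\pi(y,x)^2}{P(y)Q(x)},
\end{equation}
and put $d(y,x)=\pi(y,x)/(P(y)Q(x))$.
We claim that
\begin{equation}\label{eq:monotone}
    d(y,x')\le d(y,x)\qquad\text{if $x'\le x$ and $x$ is compatible with $y$.}
\end{equation}

Suppose instead that $d(y,x')>d(y,x)$.
Both $d(\cdot,x)$ and $d(\cdot,x')$ have mean $1$ under $P$, so there is $y'$ with $d(y',x)>d(y',x')$.
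In particular $\pi(y',x)>0$.
Hence $x$ is compatible with $y'$, and so is $x'\le x$.
Subtract a small mass from $(y,x')$ and $(y',x)$, and add it to $(y,x)$ and $(y',x')$.
The result is again a coupling supported on compatible pairs.
The derivative of \eqref{eq:chi} along this change is
\[
    2\bigl(d(y,x)-d(y,x')\bigr)+2\bigl(d(y',x')-d(y',x)\bigr)<0.
\]
This contradicts minimality and proves \eqref{eq:monotone}.

To prove \eqref{eq:no-leak}, fix a value $y$ of $(B,\tau)$.
Replacing $J$ by $J\setminus B$, we may assume that $J\cap B=\varnothing$.
Let $x^J$ be obtained from $x$ by setting the coordinates in $J$ equal to $1$.
Then $d(y,x^J)\le d(y,x)$ for every $x$.
Indeed, this is \eqref{eq:monotone} when $x$ is compatible with $y$, and otherwise both sides vanish.
Since $Q$ is a product measure,
\[
    \PP(J\subseteq W\mid y)=p_1^{|J|}\sum_xQ(x)\,d(y,x^J)\le p_1^{|J|}\sum_xQ(x)\,d(y,x)=p_1^{|J|}.\qedhere
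\]
\end{proof}

\section{Proof of moment bound}\label{sec:moment}
In this section $0<p\le1/2$, the set $W$ has law $\mu_p$, and all $L^s$ norms are taken under $\mu_p$.
For $F\colon\{0,1\}^N\to\mathbb R$, let $D_iF=F|_{x_i=1}-F|_{x_i=0}$ and $D_J=\prod_{i\in J}D_i$.

\begin{definition}
Let $0<\alpha\le\sigma$ and $L\ge1$.
The function $F$ is \emph{$(\alpha,\sigma,L)$-global} if
\[
    \norm{D_JF}_1\le L^{|J|}\alpha\quad\text{and}\quad\norm{D_JF}_\infty\le L^{|J|}\sigma\qquad\text{for all }J\subseteq[N].
\]
\end{definition}

After $W$ is mixed into a denser set, the high moments of a global function are governed almost entirely by $\alpha$.

\begin{theorem}[Moment bound]\label{thm:moment}
For all $\gamma\in(0,1)$ and $L\ge1$ there is $c=c(\gamma,L)>0$ with the following property.
Let $U=W\cup X_q$ and $u=p\oplus q$, and let $s\ge2$ satisfy $sp/u\le c$.
If $F$ is $(\alpha,\sigma,L)$-global, then
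\[
    \EE\bigl|\EE[F(W)\mid U]\bigr|^s\le(\alpha^{1-\gamma}\sigma^\gamma)^{s-2}\,\norm F_2^2.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:moment} is modeled on the global hypercontractive inequalities of Keevash, Lifshitz, Long, and Minzer \cite{KLLM} and of Keller, Lifshitz, and Marcus \cite{KLM}.
The scheme of Lemma~\ref{lem:tensor}, a tensorized bound in terms of all derivatives, comes from those papers.
We need an operator between two different densities and a linear relation between $s$ and $u/p$, so we give a full proof.
\end{remark}

Expand $F(x)=\sum_Ic_I\prod_{i\in I}(x_i-p)$, and for $\beta>0$ define
\[
    \norm F_{(\beta)}^2=\sum_I(\beta p)^{|I|}c_I^2.
\]
This quantity increases with $\beta$, and $\norm F_{(1-p)}=\norm F_2$.
The coefficients of $D_JF$ are the numbers $c_{I\cup J}$ with $I\cap J=\varnothing$.
Consequently,
\begin{equation}\label{eq:doubling}
    \sum_J(\beta p)^{|J|}\norm{D_JF}_{(\beta)}^2=\norm F_{(2\beta)}^2.
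\end{equation}

\begin{lemma}\label{lem:tensor}
Let $s\ge2$, $\rho>0$, and $\beta=3s\rho$.
Let $Z_1,\ldots,Z_N$ be independent, with $\EE Z_i=0$, $|Z_i|\le\rho$, and $\EE Z_i^2\le\rho p$.
Write $Z^I=\prod_{i\in I}Z_i$.
If $\norm{D_JF}_{(\beta)}\le\beta^{-|J|}\theta$ for every $J$, then
\[
    \EE\Bigl|\sum_Ic_IZ^I\Bigr|^s\le\theta^{s-2}\norm F_{(2\beta)}^2.
\]
\end{lemma}
\begin{proof}
Let $A,A'$ be vectors in a Euclidean space, with norms $x$ and $y$.
On $[-\rho,\rho]$, the second derivative of $z\mapsto\norm{A+zA'}^s$ is at most $s^2y^2(x+\rho y)^{s-2}$.
Since $x+\rho y\le(1+1/s)\max\{x,s\rho y\}$, we have
\[
    (x+\rho y)^{s-2}\le3x^{s-2}+3(s\rho y)^{s-2}.
\]
The linear term in Taylor's formula has mean zero, so
\begin{align}
    \EE\norm{A+Z_iA'}^s
    &\le x^s+\frac s2\,\beta p\,y^2x^{s-2}+\frac{3s}2\,p(s\rho)^{s-1}y^s\notag\\
    &\le(x^2+\beta py^2)^{s/2}+p\beta^{s-1}y^s.\label{eq:one-coordinate}
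\end{align}
The last step uses the convexity of $z\mapsto z^{s/2}$ and the inequality $3s/2\le3^{s-1}$.

We now show by induction on $N$ that, for coefficients $c_I$ in any Euclidean space,
\begin{equation}\label{eq:tensorized}
    \EE\Bigl\lVert\sum_Ic_IZ^I\Bigr\rVert^s
    \le\sum_J(p\beta^{s-1})^{|J|}\Bigl(\sum_{I\cap J=\varnothing}(\beta p)^{|I|}\norm{c_{I\cup J}}^2\Bigr)^{s/2}.
\end{equation}
The case $N=0$ is an equality.
For the inductive step, write the polynomial as $G_0+Z_NG_1$, where $G_0$ and $G_1$ do not involve $Z_N$.
By \eqref{eq:one-coordinate}, the left side of \eqref{eq:tensorized} is at most
\[
    \EE\bigl\lVert(G_0,\sqrt{\beta p}\,G_1)\bigr\rVert^s+p\beta^{s-1}\,\EE\norm{G_1}^s,
\]
where the pair lies in the orthogonal sum of two copies of the space.
Apply the induction hypothesis to both terms.
The first gives the summands of \eqref{eq:tensorized} with $N\notin J$, and the second gives those with $N\in J$.

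For real coefficients, the right side of \eqref{eq:tensorized} is
\[
    \sum_J(p\beta^{s-1})^{|J|}\norm{D_JF}_{(\beta)}^s
    \le\theta^{s-2}\sum_J(\beta p)^{|J|}\norm{D_JF}_{(\beta)}^2,
\]
and \eqref{eq:doubling} completes the proof.
\end{proof}

The obvious estimate $\norm F_2\le\alpha^{1/2}\sigma^{1/2}$ gives $\sigma$ too much weight.
We improve it by applying Lemma~\ref{lem:tensor} repeatedly with $s=4$.

\begin{lemma}\label{lem:bootstrap}
Let $\gamma_k=\frac12(\frac23)^k$ for $k\ge0$.
There is $\beta_k\in(0,1/2]$, depending only on $k$ and $L$, such that every $(\alpha,\sigma,L)$-global function $F$ satisfies
\[
    \norm{D_JF}_{(\beta_k)}\le L^{|J|}\alpha^{1-\gamma_k}\sigma^{\gamma_k}\qquad\text{for all }J\subseteq[N].
\]
\end{lemma}
\begin{proof}
The function $D_JF$ is $(L^{|J|}\alpha,L^{|J|}\sigma,L)$-global.
For each $k$ it is therefore enough to treat $J=\varnothing$.
For $k=0$ we take $\beta_0=1/2$, since $\norm F_{(1/2)}^2\le\norm F_2^2\le\alpha\sigma$.

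Assume the statement for $k$, and put
\[
    \theta=\alpha^{1-\gamma_k}\sigma^{\gamma_k},\qquad\beta=\min\{\beta_k/2,1/L\},\qquad\rho=\beta/12.
\]
Apply Lemma~\ref{lem:tensor} with $s=4$ and $Z_i=\rho(W_i-p)$, where $W_i=\one_{\{i\in W\}}$.
The polynomial $\sum_Ic_IZ^I$ equals $(\mathsf T_\rho F)(W)$, where the noise operator $\mathsf T_\rho$ averages over resampling each coordinate with probability $1-\rho$.
We obtain
\[
    \norm{\mathsf T_\rho F}_4^4\le\theta^2\norm F_{(2\beta)}^2\le\theta^4.
\]
Also $\norm{\mathsf T_\rho F}_1\le\norm F_1\le\alpha$.
By H\"older's inequality,
\[
    \norm F_{(\rho^2/2)}\le\norm F_{(\rho^2(1-p))}=\norm{\mathsf T_\rho F}_2\le\alpha^{1/3}\theta^{2/3}=\alpha^{1-\gamma_{k+1}}\sigma^{\gamma_{k+1}}.
\]
We may thus take $\beta_{k+1}=\rho^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Choose $k$ with $\gamma_k\le\gamma$, and let $c=\frac13\min\{\beta_k/2,1/L\}$.
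Put $\rho=p/u$, $\beta=3s\rho$, and $\theta=\alpha^{1-\gamma}\sigma^\gamma$.
Then $\beta\le\min\{\beta_k/2,1/L\}$.
Since $\alpha\le\sigma$, Lemma~\ref{lem:bootstrap} gives $\norm{D_JF}_{(\beta)}\le\beta^{-|J|}\theta$ for every $J$.

Given $U$, the set $W$ contains each element of $U$ independently with probability $\rho$.
Therefore
\[
    \EE[F(W)\mid U]=\sum_Ic_IZ^I,\qquad\text{where }Z_i=\rho(\one_{\{i\in U\}}-u).
\]
These variables are independent and centered, with $|Z_i|\le\rho$ and $\EE Z_i^2\le\rho^2u=\rho p$.
Now apply Lemma~\ref{lem:tensor}, and note that $\norm F_{(2\beta)}\le\norm F_2$ because $2\beta\le1/2\le1-p$.
\end{proof}

\section{Proof of reserve coupling conjecture}\label{sec:proof}
The following proposition is one round of the argument.

\begin{proposition}\label{prop:round}
For every $\eps\in(0,1]$ there are $t,\kappa\in(0,1)$ with $\kappa\le(1+\eps)t$, and $C'\ge3$, with the following property.
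Let $B$ be $a$-spread with $|B|\le r$, where $r\ge1$.
Let $\delta\in(0,1)$, and suppose that
\[
    q=C'a\log(2r/\delta)\le1.
\]
Then $B$ can be coupled with random sets $R,U,M$ so that:
\begin{enumerate}
\item $R$ has law $\mu_q$ and is independent of $B$;
\item $U$ has law $\mu_{q\oplus\kappa a}$;
\item $|M|\le r$, and $M$ is $(1-t)a$-spread conditionally on $U$;
\item $\PP(B\cup R\subseteq U\cup M)\ge1-\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the constants.}
Put
\[
    \eta=\frac\eps{12},\qquad t=\eta-\eta^2,\qquad\kappa=\eta+5\eta^2,\qquad L=3+\frac1\eta.
\]
Then $\kappa/t=1+6\eta/(1-\eta)\le1+\eps$.
Let $b_j=2^jK$ for $j\ge2$, where $K\ge1$ is so large that
\begin{equation}\label{eq:K}
    \sum_{j\ge2}b_j^{-1/4}\le\frac{\eta^2}2.
\end{equation}
Next choose $\gamma\in(0,1/7]$ so small that
\begin{equation}\label{eq:gamma}
    (1-\eta)(2b_2)^{2\gamma}\le1-\eta+\frac{\eta^2}2.
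\end{equation}
Finally, let $c=c(\gamma,L)$ be given by Theorem~\ref{thm:moment}, and set $C'=\max\{2b_2,3/(\gamma c)\}$.
All of these depend only on $\eps$.
Since $2\log2>1$, the assumption $q\le1$ implies $ab_2<1$, and in particular $a<1/4$.

\smallskip
\emph{Step 2: the coupling.}
Let $m\ge3$ be the least index with $ab_m\ge1$.
Define
\begin{align*}
    p_1&=\kappa a,& p_j&=\min\{1,ab_j\}\quad(2\le j\le m),\\
    w_1&=\eta,& w_j&=b_j^{-3/4}\quad(3\le j\le m),
\end{align*}
and let $w_2$ be the remaining mass.
By \eqref{eq:K}, $1/2\le w_2\le1-\eta$.
We have $p_{j-1}=ab_j/2$ for $3\le j\le m$, so \eqref{eq:Lambda} gives
\[
    a\Lambda\le\frac{\eta+4\eta^2}\kappa+\frac4{b_2}+8\sum_{j\ge3}b_j^{-1/4}
    \le1-\frac\eta{1+5\eta}+4\eta^2\le1.
\]
Couple $(B,\tau)$ and $\xi$ as in Theorem~\ref{thm:deadline}.
Let $R$ have law $\mu_q$ and be independent of $(B,\tau,\xi)$, and put
\[
    W=\{i:\xi_i=1\},\qquad U=W\cup R,\qquad M_0=B\setminus W.
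\]
Assertions (1) and (2) hold.
By \eqref{eq:met}, every $i\in M_0$ satisfies $2\le\xi_i\le\tau_i$.

\smallskip
\emph{Step 3: globalness.}
A \emph{pattern} is a pair $\omega=(I,\ell)$ with $\varnothing\ne I\subseteq[N]$ and $\ell\in\{2,\ldots,m\}^I$.
For such a pair define
\[
    \cE_\omega=\{I\subseteq M_0\text{ and }\tau_i=\ell_i\text{ for all }i\in I\},\qquad
    F_\omega(W)=\PP(\cE_\omega\mid W),
\]
and
\[
    \alpha_\omega=\prod_{i\in I}aw_{\ell_i},\qquad\sigma_\omega=\prod_{i\in I}ab_{\ell_i}.
\]
Note that $\sigma_\omega/\alpha_\omega\ge2^{|I|}$.
We show that $F_\omega$ is $(\alpha_\omega,\sigma_\omega,L)$-global with respect to $\mu_{p_1}$.

Given $W$, the variables $\xi_i$ with $i\notin W$ are independent and are conditioned to be at least $2$.
The event $\cE_\omega$ requires $2\le\xi_i\le\ell_i$ for all $i\in I$.
Hence
\begin{equation}\label{eq:sup}
    0\le F_\omega\le\prod_{i\in I}\frac{p_{\ell_i}-p_1}{1-p_1}\le\prod_{i\in I}p_{\ell_i}\le\sigma_\omega,
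\end{equation}
and so $\norm{D_JF_\omega}_\infty\le2^{|J|}\sigma_\omega$.

Next let $J\cap I=\varnothing$.
By \eqref{eq:no-leak}, the independence of $B$ and $\tau$, and \eqref{eq:spread},
\begin{align*}
    \PP(\cE_\omega,\ J\subseteq W)
    &\le\Bigl(\prod_{i\in I}w_{\ell_i}\Bigr)\EE\bigl[\one_{\{I\subseteq B\}}\,p_1^{|J\setminus B|}\bigr]\\
    &\le\Bigl(\prod_{i\in I}w_{\ell_i}\Bigr)\sum_{J'\subseteq J}\PP(I\cup J'\subseteq B)\,p_1^{|J\setminus J'|}
    \le\alpha_\omega(a+p_1)^{|J|}.
\end{align*}
The final bound also holds when $J$ meets $I$, since the probability is then zero.
As $a/p_1\le1/\eta$, we get
\[
    \EE[F_\omega(W)\mid J\subseteq W]\le\alpha_\omega(1+1/\eta)^{|J|}\qquad\text{for every }J.
\]
Using $1-p_1\ge1/2$, we conclude that
\[
    \norm{D_JF_\omega}_1
    \le\sum_{J'\subseteq J}\EE[F_\omega(W)\mid W\cap J=J']
    \le\sum_{J'\subseteq J}\alpha_\omega(1+1/\eta)^{|J'|}2^{|J\setminus J'|}
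    =L^{|J|}\alpha_\omega.
\]

\smallskip
\emph{Step 4: heavy patterns are rare.}
Since $R$ is independent of $(B,\tau,\xi)$,
\[
    G_\omega:=\PP(\cE_\omega\mid U)=\EE[F_\omega(W)\mid U].
\]
Let $s=\gamma^{-1}\log_2(4r/\delta)$.
Then $2\le s\le(3/\gamma)\log(2r/\delta)$, and therefore
\[
    \frac{sp_1}{q\oplus p_1}\le\frac{sa}q\le\frac3{\gamma C'}\le c.
\]
Write $x_\omega=\sigma_\omega/\alpha_\omega$.
By \eqref{eq:sup}, $\norm{F_\omega}_2^2\le\sigma_\omega\PP(\cE_\omega)$.
Theorem~\ref{thm:moment} now gives
\[
    \EE G_\omega^s\le(\alpha_\omega x_\omega^\gamma)^{s-2}\,\alpha_\omega x_\omega\,\PP(\cE_\omega).
\]
Put $h_\omega=\alpha_\omega x_\omega^{2\gamma}$, and call $\omega$ \emph{heavy} if $G_\omega>h_\omega$.
Whether $\omega$ is heavy depends only on $U$, so
\begin{align*}
    \PP(\cE_\omega,\ \omega\text{ is heavy})
    &=\EE\bigl[G_\omega\one_{\{G_\omega>h_\omega\}}\bigr]
    \le h_\omega^{1-s}\,\EE G_\omega^s\\
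    &\le x_\omega^{1-\gamma s}\,\PP(\cE_\omega)
    \le\Bigl(\frac\delta{2r}\Bigr)^{|I|}\PP(\cE_\omega).
\end{align*}
The last inequality uses $x_\omega\ge2^{|I|}$ and $2^{1-\gamma s}=\delta/(2r)<1$.

Let $\cE$ be the event that $\cE_\omega$ occurs for some heavy pattern $\omega$.
For fixed $I$, the events $\cE_{(I,\ell)}$ partition $\{I\subseteq M_0\}$.
Since $|M_0|\le r$,
\begin{equation}\label{eq:bad}
    \PP(\cE)\le\EE\sum_{\varnothing\ne I\subseteq M_0}\Bigl(\frac\delta{2r}\Bigr)^{|I|}
    \le e^{\delta/2}-1\le\delta.
\end{equation}

\smallskip
\emph{Step 5: the remainder.}
Let $M=M_0$ outside $\cE$, and $M=\varnothing$ on $\cE$.
Outside $\cE$ we have $B\cup R\subseteq U\cup M$, so (4) follows from \eqref{eq:bad}.
Clearly $|M|\le r$.
If a nonempty set $I$ lies in $M$, then $\cE_{(I,\ell)}$ occurs for some pattern $(I,\ell)$ that is not heavy.
Hence
\[
    \PP(I\subseteq M\mid U)\le\sum_\ell h_{(I,\ell)}
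    =\Bigl(a\sum_{j=2}^mw_j(b_j/w_j)^{2\gamma}\Bigr)^{|I|}.
\]
By \eqref{eq:gamma}, the term $j=2$ of the inner sum is at most $1-\eta+\eta^2/2$.
For $j\ge3$ the term equals $b_j^{-3/4+7\gamma/2}\le b_j^{-1/4}$.
By \eqref{eq:K}, the whole sum is at most $1-\eta+\eta^2=1-t$.
This proves (3).
\end{proof}

It remains to iterate.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t,\kappa,C'$ be given by Proposition~\ref{prop:round}.
For $n\ge0$ put
\[
    a_n=(1-t)^na,\qquad\delta_n=2^{-n-2}\delta,\qquad q_n=C'a_n\log(2r/\delta_n),
\]
and let $C_\eps=C'\sum_{n\ge0}(n+3)(1-t)^n$.
Since $\log(2r/\delta_n)\le(n+3)\log(2r/\delta)$, we have
\begin{equation}\label{eq:sums}
    \sum_{n\ge0}q_n\le p\le1,\qquad
    \sum_{n\ge0}\kappa a_n=\frac{\kappa a}t\le(1+\eps)a,\qquad
    \sum_{n\ge0}\delta_n=\frac\delta2.
\end{equation}
Write
\[
    \bar q_n=q_0\oplus\cdots\oplus q_{n-1},\qquad
    \bar a_n=\kappa a_0\oplus\cdots\oplus\kappa a_{n-1},\qquad
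    \bar\delta_n=\delta_0+\cdots+\delta_{n-1},
\]
all three being zero for $n=0$.
We construct pairs $(V_n,B_n)$ such that $V_n$ has law $\mu_{\bar q_n\oplus\bar a_n}$, the set $B_n$ has size at most $r$ and is $a_n$-spread conditionally on $V_n$, and
\begin{equation}\label{eq:invariant}
    B\cup X_{\bar q_n}\preceq_{\bar\delta_n}V_n\cup B_n.
\end{equation}

Start with $V_0=\varnothing$ and $B_0=B$.
Given $(V_n,B_n)$, condition on $V_n$ and apply Proposition~\ref{prop:round} to $B_n$, with parameters $a_n$ and $\delta_n$.
This produces sets $R,U,M$.
The set $R$ has law $\mu_{q_n}$ and is independent of $(V_n,B_n)$.
The conditional law of $U$ is $\mu_{q_n\oplus\kappa a_n}$ for every value of $V_n$, so $U$ is independent of $V_n$.
Put $V_{n+1}=V_n\cup U$ and $B_{n+1}=M$.
Then $V_{n+1}$ has the required law.
The set $B_{n+1}$ is $a_{n+1}$-spread given $(V_n,U)$, and hence also given $V_{n+1}$.
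By Remark~\ref{rem:order},
\[
    B\cup X_{\bar q_{n+1}}\preceq_{\bar\delta_n}V_n\cup B_n\cup R\preceq_{\delta_n}V_{n+1}\cup B_{n+1},
\]
which gives \eqref{eq:invariant} for $n+1$.

Choose $n$ so large that $\PP(B_n\ne\varnothing)\le Na_n\le\delta/2$.
Then \eqref{eq:invariant} and \eqref{eq:sums} give
\[
    B\cup X_{\bar q_n}\preceq_\delta X_{\bar q_n\oplus\bar a_n}.
\]
Since $\bar q_n\le p$, there is $p'\in[0,1]$ with $\bar q_n\oplus p'=p$.
Taking the union of both sides with $X_{p'}$ yields $B\cup X_p\preceq_\delta X_{p\oplus\bar a_n}$.
Finally, $\bar a_n\le(1+\eps)a$ by \eqref{eq:sums}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:adaptive}]
We absorb the sets in reverse order, as in the proof of \cite[Proposition~4.4]{Tran}.
Condition on $B_1,\ldots,B_{k-1}$, and apply Theorem~\ref{thm:main} to $B_k$ with error $\delta/k$.
The dominating law does not depend on the conditioning, so
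\[
    B_1\cup\cdots\cup B_k\cup X_p\preceq_{\delta/k}B_1\cup\cdots\cup B_{k-1}\cup X_{p\oplus(1+\eps)a_k}.
\]
The density of the noise has not decreased, so the theorem applies in the same way to $B_{k-1}$.
After $k$ such steps the total error is $\delta$, and the density is at most $p+(1+\eps)(a_1+\cdots+a_k)$.
\end{proof}

\end{document}
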